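# The spherical phase of the Ohta–Kawasaki energy, uniformly in the volume, and the third term of its low-density expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional sharp-interface Ohta–Kawasaki (periodic liquid drop) energy at small volume fraction $\rho$. Below a threshold independent of the size of the torus, every minimizer consists of nearly spherical droplets of nearly equal volume, spaced at distances of order $\rho^{-1/3}$. We make the Choksi–Peletier expansion of the minimal energy quantitative and uniform in the number of droplets. In the thermodynamic limit we identify the term of order $\rho^{5/3}$. In particular we obtain the error bound left open by Frank, Lewin and Seiringer.

## 1. Introduction

Let $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$, and let $G_L$ solve $-\Delta G_L=4\pi(\delta_0-L^{-3})$ with mean zero. On $[-L/2,L/2]^3$,
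$$G_L(x)=|x|^{-1}+L^{-1}g(x/L),\qquad g\text{ smooth and even}.\tag{1.1}$$
Put
$$D_L(f)=\frac12\iint G_L(x-y)f(x)f(y)\,dx\,dy,\qquad \mathcal E_L(\Omega)=P(\Omega)+D_L(1_\Omega),$$
where $P$ is the perimeter. Let $\mathcal E_{\min}(M,L)$ be the minimum of $\mathcal E_L$ under the constraint $|\Omega|=M$. Throughout,
$$\rho=M/L^3,\qquad \varepsilon=\rho^{1/3}.$$
The functional $\mathsf E^{3d}_\eta$ of Choksi and Peletier [CP], at mass $2\pi M$, is $(2\pi)^{2/3}\mathcal E_L$ with $L=(2\pi)^{-1/3}\eta^{-1}$.

We write $D$ and $\mathcal E=P+D$ for the corresponding functionals on $\mathbb R^3$, with kernel $|x|^{-1}$. A ball of volume $m$ has energy
$$b(m)=(36\pi)^{1/3}\big(m^{2/3}+m^{5/3}/5\big).$$
The ratio $b(m)/m$ is minimal at $m_*=5/2$, with value $\mu_*=b'(m_*)=3(9\pi/5)^{1/3}$.

A *configuration* $(X,q)$ is a finite set $X$ in a cubic torus of volume $V$, with charges $q_x>0$ of sum $V$. Its *site potentials* and *jellium energy* are
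$$\phi_x=\sum_{y\ne x}q_yG_{V^{1/3}}(x-y)+q_x\,g(0)V^{-1/3},\qquad W(X,q)=\frac1{2V}\sum_xq_x\phi_x .$$
Let $j_N$ be the minimum of $W(X,1)$ over $N$ unit charges. The limits
$$e_J=\lim_{N\to\infty}j_N<0,\qquad e(\rho)=\lim_{L\to\infty}L^{-3}\mathcal E_{\min}(\rho L^3,L)$$
exist and agree with their non-periodic versions; see [LLS] for the first and [ACO, FLS] for the second.

### 1.1. The best previous results

* Choksi and Peletier [CP] proved a two-term $\Gamma$-expansion for fixed $M$ and $L\to\infty$, without a rate.
* Knüpfer, Muratov and Novaga [KMN] treated $\rho\sim L^{-2}$. There the components of minimizers have bounded size, and most of them approach minimizers of $\mathcal E(F)/|F|$.
* Chodosh and Gianocca [CG] proved the conjecture of [CP] that all volume-constrained minimizers of $\mathcal E$ are balls.
* Emmert, Frank and König [EFK] found the leading term of $e(\rho)$, and Frank, Lewin and Seiringer [FLS] found the second. Combined with [CG], this gives
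$$e(\rho)=\mu_*\rho+m_*^{2/3}e_J\,\rho^{4/3}+o(\rho^{4/3}).\tag{1.2}$$
Finding any explicit error in the lower bound is stated as an open problem in [FLS].

Nearly spherical droplets were also obtained for single-droplet minimizers [CS], for critical points with a fixed number of droplets [RW], and in a screened planar model [Mu]. To my knowledge, no description of the components of three-dimensional minimizers was known at fixed small $\rho$ and arbitrary $L$.

### 1.2. New results

The letters $c,C,\rho_0$ denote positive universal constants, unless a dependence is indicated.

**Theorem 1 (structure).** *Let $\rho\le\rho_0$ and $M\ge1$, and let $\Omega$ be any minimizer. Denote its components by $F_1,\dots,F_N$, their volumes by $m_i=\frac{4\pi}3R_i^3$ and their barycenters by $x_i$. Put $\bar m=M/N$. Then:*

*(a) $\partial F_i=\{x_i+R_i(1+\eta_i(\omega))\omega:\omega\in S^2\}$, with $\|\eta_i\|_{C^2}\le C\rho$.*

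*(b) $|m_i-\bar m|\le C\varepsilon$ and $|\bar m-5/2|\le C(\varepsilon+1/M)$.*

*(c) $|x_i-x_j|\ge c/\varepsilon$ for $i\ne j$, and every point of $\mathbb T_L$ is within $C/\varepsilon$ of some $x_i$.*

*(d) The potential $v=G_L*1_\Omega$ satisfies $-C\varepsilon\le v\le C/(1+\operatorname{dist}(\cdot,\Omega))$.*

**Theorem 2 (finite volume).** *(a) For all $\rho\le\rho_0$ and $M\ge1$,*
$$-CM\varepsilon^2\le \mathcal E_{\min}(M,L)-\min_{N\ge1}N\Big\{b\big(\tfrac MN\big)+\big(\tfrac MN\big)^{5/3}j_N\,\varepsilon\Big\}\le CM\varepsilon^3 .$$

*(b) Fix $M\ge1$ such that $Nb(M/N)$ has a unique minimizer $N$, and put $m=M/N$. Let $\sigma_N^2$ be the largest empirical variance of the site potentials among minimizers for $j_N$. As $L\to\infty$,*
$$\frac{\mathcal E_{\min}(M,L)}N=b(m)+m^{5/3}j_N\,\varepsilon-\frac{m^{4/3}\sigma_N^2}{2b''(m)}\,\varepsilon^2+o(\varepsilon^2).$$
*The third term is omitted if $N=1$.*

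The thermodynamic limit involves an infinite-volume analogue of $\sigma_N$. A *jellium state* is a stationary ergodic random pair $(X,u)$, where $X\subset\mathbb R^3$ is $r$-separated and
$$-\Delta u=4\pi\Big(\sum_{x\in X}\delta_x-1\Big),\qquad |u-\operatorname{dist}(\cdot,X)^{-1}|\le K,\qquad \mathbb E\,u(0)=0,$$
for some deterministic $r,K>0$. Put
$$\phi_x=\lim_{y\to x}\big(u(y)-|y-x|^{-1}\big),\qquad \langle f\rangle=\mathbb E\sum_{x\in X\cap[0,1)^3}f_x.$$
The energy per particle is $\frac12\langle\phi\rangle$, and it is at least $e_J$ (Section 4). A *ground state* is a state with equality. Define
$$\sigma^2=\sup_{\text{ground states}}\big\langle(\phi-2e_J)^2\big\rangle .$$

**Theorem 3 (thermodynamic limit).** *Ground states exist, $\sigma^2<\infty$, and as $\rho\to0$,*
$$e(\rho)=\mu_*\rho+m_*^{2/3}e_J\,\rho^{4/3}-\frac{m_*^{4/3}}{\mu_*}\Big(e_J^2+\frac94\sigma^2\Big)\rho^{5/3}+o(\rho^{5/3}).$$

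Thus the remainder in (1.2) is negative and of exact order $\rho^{5/3}$. Like $e_J$, the constant $\sigma$ depends only on the point-charge problem, and we do not compute it. It vanishes if all ground states are Bravais lattices, as Wigner's crystallization conjecture suggests. No such hypothesis is used below.

### 1.3. Quoted results

Besides the two limits above and textbook elliptic and ergodic theory, we use the following.

* **(Q1)** Minimizers of $\mathcal E_L$ exist and have smooth boundary [KMN, Theorem 3.1]. On the boundary $H+v$ equals a constant $\lambda$, where $H$ is the sum of the principal curvatures.
* **(Q2)** Every volume-constrained minimizer of $\mathcal E$ is a ball of volume at most $V_*\approx3.51$, where $b(V_*)=2b(V_*/2)$ [CG, Theorem 1.1].
* **(Q3)** A ball of volume less than $10$ is a volume-constrained $L^1$-local minimizer of $\mathcal E$ [BC, Theorem 2.9].
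* **(Q4)** If $F$ is a radial graph $1+\eta$ with $\|\eta\|_{C^1}$ small, and has the volume and barycenter of $B_1$, then $P(F)-P(B_1)\ge c\|\eta\|_{L^2}^2$ [F].
* **(Q5)** If uniformly bounded $(\Lambda,r_0)$-minimizers of perimeter converge in $L^1$ to a ball, their boundaries are eventually radial graphs converging in $C^{1,1/4}$ [Ma, Part III], [CL].

## 2. Proof of Theorem 1

We decrease $\rho_0$ finitely many times. Note that $1/L\le\varepsilon$, since $M\ge1$. Comparison with $\lceil M^{1/3}\rceil^3$ equal balls on a cubic lattice gives $P(\Omega)\le\mathcal E_L(\Omega)\le CM$.

Let $x_0$ be a minimum point of $v$, and put $w=v-v(x_0)\ge0$. If $|\Omega'|=M$ and $f=1_{\Omega'}-1_\Omega$, minimality and (1.1) give
$$P(\Omega)\le P(\Omega')+\int wf+D_L(f),\qquad D_L(f)\le C|\Omega\triangle\Omega'|^{5/3}.\tag{2.1}$$
Here $w$ may be replaced by $v$. Green's formula for the periodic lifts gives, for all $r>0$,
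$$w(x)=\operatorname*{avg}_{\partial B_r(x)}w+\int_{\Omega\cap B_r(x)}\Big(\frac1{|x-y|}-\frac1r\Big)dy-\frac{2\pi}3\rho r^2 .\tag{2.2}$$
Using this at $x_0$ with radius $2r$, we get
$$|\Omega\cap B_r(x_0)|\le4\rho|B_r|.\tag{2.3}$$
We use Harnack's inequality in the form $\sup_{B_r}h\le C(\inf_{B_r}h+r^2\|\Delta h\|_\infty)$ for $h\ge0$ on $B_{2r}$. In particular $w\le C$ on $B_3(x_0)$.

**Step 1: a local energy bound.** Given $x$, (2.3) lets us choose $r\in[0,3]$ such that $\Omega'=(\Omega\setminus B_2(x))\cup B_r(x_0)$ has volume $M$. Then (2.1) yields
$$P(\Omega;B_2(x))+\int_{\Omega\cap B_2(x)}w\le C.\tag{2.4}$$
By Harnack's inequality,
$$|\Omega\cap B_1(x)|\ge\alpha>0\quad\Longrightarrow\quad w\le C_\alpha\text{ on }B_2(x).\tag{2.5}$$

**Step 2: restoring volume at uniform cost.** This is a uniform version of Almgren's volume-fixing argument.

Suppose $|\Omega\cap B_1(z)|\le\alpha\le|B_1|/2$ for all $z$. The relative isoperimetric inequality gives $|\Omega\cap B_1(z)|\le C\alpha^{1/3}P(\Omega;B_1(z))$. Integrating in $z$ gives $M\le C\alpha^{1/3}M$, which is false for a small universal $\alpha$. On the other hand, the mean of $|\Omega\cap B_1(z)|$ is $\rho|B_1|<\alpha$. Hence some $z$ satisfies $|\Omega\cap B_1(z)|=\alpha$, and $w\le C$ on $B_2(z)$.

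The sets $A\subset B_2$ with $P(A;B_2)\le C$ and $|A\cap B_1|=\alpha$ form a compact family in $L^1$. Each has a nonconstant indicator, so it admits a field $Y\in C_c^\infty(B_2;\mathbb R^3)$ with $\int_A\operatorname{div}Y>2$. By compactness, finitely many fields suffice. Thus there is $Y\in C_c^\infty(B_2(z);\mathbb R^3)$ with $\|Y\|_{C^2}\le C$ and $\int_\Omega\operatorname{div}Y>2$.

Let $r_0$ be small and universal. We claim that
$$P(\Omega)\le P(A)+C|A\triangle\Omega|+\int_{A\setminus\Omega}w\qquad\text{whenever }A\triangle\Omega\Subset B_{r_0}(x).\tag{2.6}$$
We may assume $P(A)\le P(\Omega)$. Then $P(A;B_2(z))\le C$ by (2.4), and $\int_A\operatorname{div}Y>1$. Flowing $A$ along $Y$ for a time $O(|A\triangle\Omega|)$ produces a set $A'$ of volume $M$ with
$$A\triangle A'\subset B_2(z),\qquad |P(A')-P(A)|+|A\triangle A'|\le C|A\triangle\Omega|.$$
Applying (2.1) to $A'$ proves (2.6).

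**Step 3: bounded potential and bounded components.** For $x\in\overline\Omega$ put $f(r)=|\Omega\cap B_r(x)|>0$. Take $A=\Omega\setminus B_r(x)$ in (2.6). The isoperimetric inequality gives $cf^{2/3}\le2f'+Cf$ for a.e. $r<r_0$. Hence
$$|\Omega\cap B_1(x)|\ge c\qquad(x\in\overline\Omega).\tag{2.7}$$
By (2.5), $w\le C$ on $\overline\Omega$. Since $w$ is subharmonic elsewhere, $w\le C$ everywhere. So (2.6) says that $\Omega$ is a $(\Lambda,r_0)$-minimizer of perimeter with universal constants.

Suppose a component of the lift of $\Omega$ contains $x$ and leaves $B_{2n}(x)$. It then contains points at distances $2,4,\dots,2n$ from $x$. Apply (2.7) at these points and (2.2) with $r=8n$:
$$C\ge w(x)\ge c\log n-C\rho n^2 .$$
This is false for a large universal $n$ and small $\rho_0$ (compare [KMN]). Therefore $\operatorname{diam}F_i\le C$.

We also have $m_i\ge c$. Indeed, the proof of (2.7) applies to $F_i$ alone, with $A=\Omega\setminus(F_i\cap B_r(x))$.

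**Step 4: separation.** We adapt Lieb's argument for point charges (see [Le, Lemma 25]). Put
$$v_i=G_L*1_{\Omega\setminus F_i},\qquad U_i(y)=\operatorname*{avg}_{F_i+y}v_i .$$
Then $-\Delta U_i=4\pi(n_i-\rho_i)$, where $\rho_i\le\rho$ and $n_i(y)=|(F_i+y)\cap(\Omega\setminus F_i)|/m_i$.

Let $y_0$ be any minimum point of $U_i$. As in (2.3), $\int_{B_r(y_0)}n_i\le4\rho|B_r|$. If $F_j$, $j\ne i$, is at distance $\delta$ from $F_i+y_0$, this integral is at least $m_j\ge c$ for $r=\delta+C$. Hence $\delta\ge c/\varepsilon$.

Moving $F_i$ to $F_i+y_0$ is therefore admissible, and it changes the energy by exactly $m_i(U_i(y_0)-U_i(0))$. So $0$ is also a minimum point of $U_i$, and the preceding estimate gives
$$\operatorname{dist}(F_i,F_j)\ge c/\varepsilon.$$
By (2.3) and (2.7), also $\operatorname{dist}(x_0,\Omega)\ge c/\varepsilon$.

**Step 5: the external potential.** Put $F_0=\emptyset$. Choose $r_1=c/\varepsilon$ so that the balls $B_{4r_1}(x_i)$, $0\le i\le N$, are embedded and disjoint. On the $i$-th ball define
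$$h_i=v-v_{F_i},\qquad\text{where } v_F=|\cdot|^{-1}*1_F .$$
Then $\Delta h_i=4\pi\rho$. The bound $h_i\ge v(x_0)-C\varepsilon$ holds on the boundary of the ball. By the maximum principle it holds inside, with a larger $C$.

For $i=0$, Harnack's inequality gives $w\le C\varepsilon$ on $B_{2r_1}(x_0)$. For $i\ge1$, (1.1) gives $|h_i-v_i|\le C/L$ and $v_i\le v+C/L$. By Step 4,
$$\operatorname*{avg}_{F_i}h_i\le U_i(0)+C\varepsilon\le U_i(x_0-x_i)+C\varepsilon\le v(x_0)+C\varepsilon .$$
Harnack's inequality now gives $|h_i-v(x_0)|\le C\varepsilon$ on $B_{2r_1}(x_i)$. By subharmonicity, $w\le C\varepsilon$ outside these balls. Since $v$ has mean zero,
$$0\le-v(x_0)=\operatorname*{avg}_{\mathbb T_L}w\le C\varepsilon+C\rho r_1^2\le C\varepsilon .$$
Together with interior estimates, this gives
$$|h_i|\le C\varepsilon,\qquad|\nabla^2h_i|\le C\rho\qquad\text{on }B_{r_1}(x_i).\tag{2.8}$$

If $x$ is at distance at least $2r\ge4r_1$ from $x_1,\dots,x_N$, then (2.2) gives $0\le C\varepsilon-\frac{2\pi}3\rho r^2$. So $r\le C/\varepsilon$. This proves (c) and (d).

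Since $\nabla U_i(0)=0$ and $g$ is even, we have the force balance
$$\int_{F_i}\nabla h_i=0.\tag{2.9}$$
Put $p_i=h_i(x_i)$. By (2.8) and (2.9), on any ball of universal radius about $x_i$,
$$|p_i|\le C\varepsilon,\qquad\|h_i-p_i\|_{C^1}\le C\rho .\tag{2.10}$$

We also record an exchange inequality. Let $A_i\subset B_{r_1}(x_i)$, $0\le i\le N$, have total volume $M$, and put $\vartheta=\sum|A_i\triangle F_i|$. Then
$$\sum\mathcal E(F_i)\le\sum\mathcal E(A_i)+C\varepsilon(\vartheta+\vartheta^2).\tag{2.11}$$
To see this, insert $v=v_{F_i}+h_i$ in (2.1). Use (2.8), the bound $|G_L|\le C\varepsilon$ between different balls, and $|G_L-|\cdot|^{-1}|\le C\varepsilon$ within one ball.

**Step 6: shapes.** Take any sequence of minimizers with $\rho\to0$, and one centered component of each. Along a subsequence the components converge in $L^1$ to a set of positive volume. By (2.11) and lower semicontinuity, the limit minimizes $\mathcal E$ among bounded sets of its volume; volumes are matched by small dilations. By truncation, it minimizes among all sets of its volume.

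Now (Q2) and (Q5) show that, for small $\rho_0$, every $m_i\le4$ and every $F_i$ is a radial graph with $\|\eta_i\|_{C^{1,1/4}}$ as small as we wish.

Drop the index $i$, and let $B$ be the ball with the volume and barycenter of $F$. Dilating both sets to volume $5$ and using (Q3) gives $D(B)-D(F)\le\frac m5(P(F)-P(B))$. By (Q4),
$$\mathcal E(F)-b(m)\ge\tfrac15\big(P(F)-P(B)\big)\ge c\|\eta\|_{L^2}^2.\tag{2.12}$$
Next replace $F$ by $B$ in (2.1). The function $f=1_B-1_F$ has integral zero, so (2.10) and (1.1) give
$$\mathcal E(F)-b(m)\le\int(h-p)f+D_L(f)-D(f)\le C\rho\|f\|_1+CL^{-3}\|f\|_1^2 .$$
Since $L^{-3}\le\rho$ and $\|f\|_1\le C\|\eta\|_{L^2}$, we get $\|\eta\|_{L^2}\le C\rho$.

To improve the norm, regard $v_F|_{\partial F}$ as a function on $S^2$. We have
$$\|v_F-m/R\|_{C^{0,1/4}(S^2)}\le C\|\eta\|_{C^1}.$$
For $v_B$ in place of $v_F$ this is immediate. For $v_F-v_B$, integrate $|x-y|^{-1}$ and the inequality
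$$\big||x-y|^{-1}-|x'-y|^{-1}\big|\le|x-x'|^{1/4}\big(|x-y|^{-5/4}+|x'-y|^{-5/4}\big)$$
over a shell of thickness $C\|\eta\|_\infty$ containing $F\triangle B$.

Since $b'(m)=(2+m)/R$, the equation in (Q1) becomes
$$H-2/R=\lambda'+O(\|\eta\|_{C^1}+\rho)\quad\text{in }C^{0,1/4},\qquad\lambda'=\lambda-b'(m)-p .$$
Evaluating at the maximum and minimum of $\eta$ shows $|\lambda'|\le C(\|\eta\|_{C^1}+\rho)$. The left side is a uniformly elliptic quasilinear operator in $\eta$ that vanishes at $\eta=0$, and its coefficients are bounded in $C^{0,1/4}$. Schauder estimates give
$$\|\eta\|_{C^{2,1/4}}\le C(\|\eta\|_{C^{1,1/4}}+\rho).$$
Interpolation with the $L^2$ bound proves (a). It also gives
$$b'(m_i)+p_i=\lambda+O(\rho).\tag{2.13}$$

**Step 7: volumes.** Suppose $N\ge2$. Let $s^3,t^3$ be limiting volumes of two distinct components along a sequence with $\rho\to0$. By (2.11), they minimize $b(m)+b(m')$ over $m,m'\ge0$ with the same sum.

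Up to positive factors, $b'(s^3)=2/s+s^2$ and $b''(s^3)=s^{-1}-s^{-4}$. If $s\ne t$, the first-order condition gives $st(s+t)=2$. Then $b''(s^3)+b''(t^3)$ is a positive multiple of $-(s^{-2}-t^{-2})^2<0$, which is impossible. So $s=t$. Moreover $2b(s^3)\le b(2s^3)$, which forces $s^3\ge V_*/2$.

Hence, for small $\rho_0$, all $m_i$ lie in $[3/2,4]$, where $b''\ge c$. Let $\bar p$ be the mean of the $p_i$. Then (2.10) and (2.13) give $|m_i-\bar m|\le C\varepsilon$, and more precisely
$$m_i-\bar m=-\frac{p_i-\bar p}{b''(\bar m)}+O(\varepsilon^2).\tag{2.14}$$
By (2.12) and convexity, for every $N\ge1$,
$$\sum\mathcal E(F_i)\ge\sum b(m_i)\ge Nb(\bar m).\tag{2.15}$$

It remains to estimate $\bar m$, and we may assume $N$ is large. Dilating $F_i$ by the volume factor $1+t$ changes its energy by $tm_i(b'(\bar m)+O(\varepsilon))+O(t^2)$, and the symmetric difference is $O(|t|)$. We apply (2.11) twice, with $|t|\le C/N$.

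* Let $A_0$ be a ball of volume $m_*$ and shrink all the $F_i$. This gives $b'(\bar m)\le\mu_*+C(\varepsilon+1/N)$.
* Delete $F_1$, whose energy is at least $\mu_*m_1$, and enlarge the others. This gives $b'(\bar m)\ge\mu_*-C(\varepsilon+1/N)$.

Since $\mu_*=b'(m_*)$ and $M\le4N$, (b) follows. ∎

## 3. Reduction to point charges

Separation on a torus always refers to the periodic lift. We write $G$ and $D_{\mathbb T}$ for the Green function and Coulomb energy of the torus under consideration. We use two elementary facts.

* **(T)** $D_{\mathbb T}(f)$ is the minimum of $\frac1{8\pi}\int|E|^2$ over periodic fields with $\operatorname{div}E=4\pi(f-\operatorname{avg}f)$.
* **(B)** A bounded function $f$ of integral zero, supported in a cube of side $R$, is the divergence of a field supported in that cube and bounded by $CR\|f\|_\infty$. (Integrate one variable at a time.)

We smear charges as in [LN]. Fix a radial probability density $\chi\in C_c^\infty(B_a)$, and put
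$$\chi_x=\chi(\cdot-x),\qquad d=D(\chi),\qquad k=\frac{2\pi}3\int|y|^2\chi(y)\,dy .$$
By Newton's theorem, $\Gamma=|\cdot|^{-1}-\chi*\chi*|\cdot|^{-1}$ is supported in $B_{2a}$. Its integral is $2k$, and $G-\chi*\chi*G$ is the periodization of $\Gamma$ minus $2k/V$. Hence a $2a$-separated configuration satisfies
$$VW(X,q)=D_{\mathbb T}\Big(\sum q_x\chi_x\Big)-d\sum q_x^2-kV.\tag{3.1}$$

**Lemma 4.** *Let $(X,q)$ be $8a$-separated with $q_x\le K$. Let $m\in[1/K,K]$, $\ell=m^{1/3}/\varepsilon$ and $L=\ell V^{1/3}$. Let $F_x$ have volume $mq_x$, barycenter $\ell x$ and diameter at most $K$. For small $\varepsilon$, the union of the $F_x$ has density $\varepsilon^3$ in $\mathbb T_L$, and*
$$\mathcal E_L\Big(\bigcup F_x\Big)=\sum\mathcal E(F_x)+Vm^{5/3}\varepsilon\,\big[W+O(\varepsilon^2(1+|W|))\big],\qquad W=W(X,q).$$
*The constants depend only on $a$ and $K$.*

*Proof.* Put $\nu_x=(\ell^3/m)1_{F_x}(\ell\,\cdot)$. It has mass $q_x$ and is supported in $B_a(x)$. By scaling and the identity for $\Gamma$,
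$$\mathcal E_L\Big(\bigcup F_x\Big)-\sum\mathcal E(F_x)=m^{5/3}\varepsilon\Big[D_{\mathbb T}\Big(\sum\chi*\nu_x\Big)-\sum D(\chi*\nu_x)-kV\Big].$$
Since $\nu_x$ has barycenter $x$, Taylor's formula gives $\chi*\nu_x-q_x\chi_x=O(\varepsilon^2)$. These differences have integral zero and are supported in the balls $B_{2a}(x)$. By (B) and (T), their sum has $D_{\mathbb T}\le C\varepsilon^4V$. Now use Cauchy–Schwarz for $D_{\mathbb T}$, and (3.1). ∎

The droplets of a minimizer have charges $1+O(\varepsilon)$. We cannot simply replace these by $1$, because the Coulomb energy of the difference need not be $O(V)$ on a large torus. The next lemma overcomes this.

**Lemma 5.** *Minimizers for $j_N$ are $c$-separated. Moreover, let $X$ be a $2a$-separated set of $N$ points in the torus of volume $N$, and suppose $\operatorname{div}E=4\pi(\sum\chi_x-1+f)$. Then for $0<s\le1$,*
$$\frac1{8\pi}\operatorname{avg}|E|^2\ge j_N+d+k-Cs-\frac{2\pi}s\operatorname{avg}f^2 .$$

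*Proof.* For $0\le s\le1$ let
$$Y_s(x)=\frac{4\pi}N\sum_{p\ne0}\frac{e^{ip\cdot x}}{|p|^2+s},$$
where $p$ runs over the dual lattice. The function $Z_s=G-Y_s$ has nonnegative Fourier coefficients, and
$$|Z_s|\le\frac{4\pi}N\sum_{p\ne0}\frac1{|p|^2(|p|^2+1)}\le C.$$
Thus $|Y_s-|\cdot|^{-1}|\le C$, with the torus distance. Define
$$H_s(X)=NW(X,1)-\frac12\sum_{x,y}Z_s(x-y)=\frac12\sum_{x\ne y}Y_s(x-y)+\text{const}(s,N).$$

First let $X$ minimize $H_s$. Each $x\in X$ minimizes $u_x=\sum_{y\ne x}Y_s(\cdot-y)$. So $h=u_x-u_x(x)\ge0$ solves
$$(-\Delta+s)h=4\pi\Big(\sum_{y\ne x}\delta_y-\beta\Big),\qquad\beta=\frac{N-1}N+\frac{s\,u_x(x)}{4\pi}.$$
We have $\beta\le1$ because $u_x$ has mean zero, and $4\pi\beta=\Delta h(x)\ge0$.

The Dirichlet Green function of $(-\Delta+s)/4\pi$ on $B_1$, with pole at the center, lies between $\sinh(1-r)/(r\sinh1)$ and $1/r$. Another point at distance $r<1$ from $x$ therefore forces
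$$0=h(x)\ge\frac{\sinh(1-r)}{r\sinh1}-2\pi.$$
Hence $X$ is $2r_2$-separated for a universal $r_2>0$. The case $s=0$ proves the first claim. By Harnack's inequality, $h\le C$ on $B_{r_2}(x)$.

Let $u=\sum_xY_s(\cdot-x)$. Since $u_x\le u+C$, we have $u_x(x)\le\min u+C$. Thus
$$0\le u-\min u\le C+|\cdot-x|^{-1}\quad\text{on }B_{r_2}(x).$$
Away from $X$ we have $\Delta u=su+4\pi\ge s\min u+4\pi\ge0$; the last inequality follows by evaluating at a minimum point. So $u-\min u\le C$ outside these balls. As $u$ has mean zero, $\int u^2\le CN$.

By Fourier series, $\partial_sH_s(X)=-\frac1{8\pi}\int u^2$. For fixed $N$, the function $s\mapsto\min H_s$ is Lipschitz. Where it is differentiable, its derivative equals $\partial_sH_s$ at a minimizer. Integrating in $s$,
$$\min H_s\ge Nj_N-CNs.\tag{3.2}$$

Now let $X,E,f$ be as in the statement, and put $\mu=\sum\chi_x$. By (3.1), the positivity of $\widehat Z_s$ and $|\hat\chi|\le1$,
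$$H_s(X)+N(d+k)\le\frac12\iint Y_s(x-y)\mu(x)\mu(y)\,dx\,dy.$$
For $p\ne0$ we have $\hat\mu=ip\cdot\hat E/4\pi-\hat f$, so
$$|\hat\mu|^2\le(|p|^2+s)\Big(\frac{|\hat E|^2}{16\pi^2}+\frac{|\hat f|^2}s\Big).$$
Hence $H_s(X)+N(d+k)\le\frac1{8\pi}\int|E|^2+\frac{2\pi}s\int f^2$. Combine this with (3.2). ∎

**Proof of Theorem 2.** (a) The $j_N$ are bounded. Comparison with $N=\lceil M\rceil$ shows that an optimal $N$ has $c\le M/N\le C$. Placing equal balls at a minimizer for $j_N$ and using Lemmas 4 and 5 gives the upper bound.

For the lower bound, associate to a minimizer $\Omega$ the configuration
$$X=\{x_i/\ell\},\qquad q_{x_i/\ell}=m_i/\bar m,\qquad\ell=\bar m^{1/3}/\varepsilon,\qquad V=N.\tag{3.3}$$
It is $8a$-separated for a universal $a$, and $q_x=1+O(\varepsilon)$. Apply Lemma 5 to the field of $\sum q_x\chi_x$, with $f=\sum(q_x-1)\chi_x$ and $s=\varepsilon$. With (3.1), this gives the first inequality in
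$$j_N-C\varepsilon\le W(X,q)\le j_N+C\varepsilon^2.\tag{3.4}$$
The second follows from Lemma 4, (2.15) and comparison with $N$ equal balls. Now Lemma 4, (2.15) and (3.4) prove the lower bound.

(b) By Lemma 4 and (2.15), for large $L$ the number of components is the optimal $N$. If $N=1$, the claim follows from these two results directly. Otherwise write $q=1+\varepsilon\xi$, with $\xi$ bounded and $\sum\xi_x=0$. Lemma 4, (2.12) and Taylor expansion give
$$\mathcal E_L(\Omega)\ge Nb(m)+Nm^{5/3}\varepsilon W(X,1)+\varepsilon^2\sum_x\Big(\tfrac12m^2b''(m)\xi_x^2+m^{5/3}\xi_x\phi_x\Big)+O_M(\varepsilon^3),$$
where $\phi_x$ are the site potentials of $(X,1)$. Equality holds for unions of balls. The minimum of the sum over $\xi$ is $-Nm^{4/3}\operatorname{Var}(\phi)/(2b''(m))$.

Since $W(X,1)\ge j_N$, and $X$ accumulates only at minimizers for $j_N$ by (3.4), the lower bound follows. Balls placed at a minimizer of largest variance, with the optimal $\xi$, give the upper bound. ∎

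## 4. Minimizers converge to jellium ground states

Let $Q_R$ be the centered cube of side $R$.

**Lemma 6.** *Let $X\subset\mathbb R^3$ be $6a$-separated and $\beta>0$. If $E$ is bounded and $\operatorname{div}E=4\pi(\sum\chi_x-\beta)$, then*
$$\liminf_{R\to\infty}\frac1{8\pi}\operatorname*{avg}_{Q_R}|E|^2\ge\beta d+\beta^{4/3}e_J+\beta^2k .$$

*Proof.* By scaling, assume $\beta=1$. Gauss' theorem gives $\#(X\cap Q_R)=R^3+O(R^2)$. It suffices to take $R^3=N\in\mathbb N$.

Keep the points of $X\cap Q_{R-K}$, with $K$ a large constant, so that at most $N$ remain. Add the missing $O(R^2)$ points, each at distance $2a$ from a different retained point. Multiply $E$ by a cutoff that equals $1$ on $Q_{R-2}$ and vanishes near $\partial Q_R$.

Lemma 5 now applies on $\mathbb T_R$, with a bounded $f$ supported in a set of volume $O(R^2)$. Take $s=R^{-1/2}$. ∎

For a jellium state, choose $a$ so that $X$ is $8a$-separated. Then $\psi=\chi*u$ is bounded with all its derivatives, and $E=-\nabla\psi$ satisfies $\operatorname{div}E=4\pi(\sum\chi_x-1)$. In particular $\langle1\rangle=1$. The identity $u-\chi*\chi*u=\sum\Gamma(\cdot-x)-2k$ and an integration by parts give
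$$\int\chi_x\psi=\phi_x+2(d+k),\qquad\frac1{8\pi}\mathbb E|E|^2=\frac12\langle\phi\rangle+d+k.\tag{4.1}$$
So Lemma 6 gives $\frac12\langle\phi\rangle\ge e_J$. One recovers $u$ from $(X,\psi)$ by
$$u=\psi-k+\sum_x\big(|\cdot|^{-1}-\chi*|\cdot|^{-1}\big)(\cdot-x).\tag{4.2}$$

**Proposition 7.** *Ground states exist. Along any sequence of minimizers with $\varepsilon\to0$ and $N\to\infty$,*
$$\limsup\ \frac1N\sum_i\Big(\frac{p_i}{\bar m^{2/3}\varepsilon}-2e_J\Big)^2\le\sigma^2 .$$

*Proof.* We pass to a stationary limit, in the spirit of [SS, RS]. The main difficulty is to exclude slow oscillations of the potential, which cost no energy in the limit but would add to the variance. We do this with the stress tensor.

**Step 1: the limit.** Index the sequence by $n$, and pass to a subsequence realizing the limsup. Use (3.3) and the densities $\nu_x$ from Lemma 4. Put $u_n=(\ell/\bar m)v(\ell\,\cdot)$ and $\psi_n=\chi*u_n$. Then
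$$-\Delta\psi_n=4\pi\Big(\sum\chi*\nu_x-1\Big),\qquad\operatorname{avg}\psi_n=0,\qquad\chi*\nu_x=\chi_x+O(\varepsilon).$$
By Theorem 1(d), $|u_n|\le C/\operatorname{dist}(\cdot,X_n)$. Hence $\|\psi_n\|_{W^{3,\infty}}\le C$. By (3.1), (3.4) and the proof of Lemma 4,
$$\frac1{8\pi}\operatorname{avg}|\nabla\psi_n|^2\to e_J+d+k.$$

On $B_{4a}(x)$, where $x=x_i/\ell$, the function $u_n$ is $|\cdot|^{-1}*\nu_x$ plus a rescaled copy of $h_i$. That copy has Laplacian $4\pi$, so convolution with $\chi*\chi$ adds $2k$ to it. Using (2.9), and the fact that the self-force vanishes by antisymmetry, we obtain
$$\int(\chi*\nu_x)\nabla\psi_n=0,\qquad\int\chi_x\psi_n=\frac{p_i}{\bar m^{2/3}\varepsilon}+2(d+k)+O(\varepsilon).\tag{4.3}$$

Consider the pairs $(X,\psi)$ with $X$ being $8a$-separated and $\|\psi\|_{W^{3,\infty}}\le C$. They form a compact metrizable space under vague convergence of counting measures and $C^2_{\rm loc}$ convergence. Along a subsequence, the laws of uniformly random translates of $(X_n,\psi_n)$ converge to a stationary law $\mathbb P$.

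Under $\mathbb P$, the field $E=-\nabla\psi$ satisfies $\operatorname{div}E=4\pi(\sum\chi_x-1)$ almost surely, and
$$\frac1{8\pi}\mathbb E|E|^2=e_J+d+k.\tag{4.4}$$
By Lemma 6 no ergodic component has smaller energy. So (4.4) holds in almost every ergodic component. We must show that $\mathbb E\psi(0)=0$ in almost every component.

**Step 2: all components have the same mean stress.** Define a matrix-valued measure $\Sigma$ by
$$\int\zeta\,d\Sigma=\frac1{4\pi}\int\zeta\,\Big(E\otimes E-\tfrac12|E|^2I\Big)+\sum_x\int\!\!\int_0^1\zeta\big(x+t(y-x)\big)\,\chi_x(y)\,E(y)\otimes(y-x)\,dt\,dy .$$
Fix an ergodic component satisfying (4.4). In it, the mean density of $\Sigma$ is
$$\bar\Sigma=\frac1{4\pi}\mathbb E\Big(E\otimes E-\tfrac12|E|^2I\Big)+\Big\langle\int\chi_x\,E\otimes(y-x)\,dy\Big\rangle .$$

Let $B$ be a matrix, $A=I+tB$ and $J=\det A$, with $|t|$ small. By Taylor expansion and (B),
$$\chi-J^{-1}\chi(A^{-1}\cdot)=\operatorname{div}z_t,\qquad z_t(y)=t\chi(y)By+O(t^2),$$
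with $z_t$ supported in a fixed cube. The bounded field
$$E^t(y)=J^{-1}AE(A^{-1}y)+4\pi\sum_xz_t(y-Ax)$$
has divergence $4\pi(\sum\chi_{Ax}-J^{-1})$. By the ergodic theorem and (4.4),
$$J\lim_{R\to\infty}\frac1{8\pi}\operatorname*{avg}_{Q_R}|E^t|^2=e_J+d+k+t\,B:\bar\Sigma+O(t^2).$$
By Lemma 6, the left side is at least $d+J^{-1/3}e_J+J^{-1}k$. Both signs of $t$ are allowed and $B$ is arbitrary. Hence
$$\bar\Sigma=\Sigma_0:=-(e_J/3+k)I .$$

**Step 3: the stress controls the potential.** Define $\Sigma_n$ like $\Sigma$, using $E_n=-\nabla\psi_n$ and $\chi*\nu_x$ in place of $\chi_x$. The divergence of its first part is $(\sum\chi*\nu_x-1)E_n$. By the first identity in (4.3), the divergence of its second part is $-\sum(\chi*\nu_x)E_n$. We obtain the exact identity
$$\operatorname{div}\Sigma_n=\nabla\psi_n .$$
Thus $|\hat\psi_n(p)|\le|\hat\Sigma_n(p)|$ for $p\ne0$, while $\hat\psi_n(0)=0$. For every probability density $\zeta\in C_c^\infty$,
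$$\operatorname{avg}|\zeta*\psi_n|^2\le\operatorname{avg}|\zeta*\Sigma_n-\Sigma_0|^2 .$$
Replacing $\chi*\nu_x$ by $\chi_x$ changes $\zeta*\Sigma_n$ by $O(\varepsilon)$. Letting $n\to\infty$ gives
$$\mathbb E|\zeta*\psi(0)|^2\le\mathbb E|\zeta*\Sigma(0)-\Sigma_0|^2 .$$

Take $\zeta=\chi*(R^{-3}1_{Q_R})$ and let $R\to\infty$. By the mean ergodic theorem and Step 2, the right side tends to zero. Hence $\psi$ has mean zero in almost every ergodic component.

By (4.1), (4.2) and (4.4), almost every component is therefore a ground state. By (4.3), the average in the proposition converges to $\langle(\phi-2e_J)^2\rangle$ computed under $\mathbb P$. By ergodic decomposition this is at most $\sigma^2$. ∎

## 5. Proof of Theorem 3

Put $\gamma=m_*^{2/3}$ and $\kappa=\mu_*/9$, and define
$$\Psi(\varepsilon)=\frac{e(\varepsilon^3)}{\varepsilon^3}-\mu_*,\qquad\Phi(\varepsilon)=\frac{\Psi(\varepsilon)}\varepsilon+\frac{\gamma^2e_J^2}{\mu_*}\,\varepsilon .$$
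We must prove
$$\Phi(\varepsilon)=\gamma e_J-\frac{\gamma^2\sigma^2}{4\kappa}\,\varepsilon+o(\varepsilon).\tag{5.1}$$
Letting $L\to\infty$ in Theorem 2(a) already gives
$$\Phi(\varepsilon)=\gamma e_J+O(\varepsilon).\tag{5.2}$$

By periodic repetition, $e(\rho)\le L^{-3}\mathcal E_L(\Omega)$ for every set of density $\rho$. Apply Lemma 4 to balls. For bounded $W$ we get
$$\Psi(\varepsilon)\le \mathcal I(m,q)+m^{2/3}\varepsilon W(X,q)+O(\varepsilon^3),\tag{5.3}$$
where
$$\mathcal I(m,q)=\frac1{mV}\sum_x\big(b(mq_x)-\mu_*mq_x\big).$$
We shall use
$$b(m_*y)-\mu_*m_*y=\kappa m_*(y-1)^2+O(|y-1|^3)\tag{5.4}$$
and
$$\min_\delta\Big(\kappa\delta^2+\tfrac23\gamma e_J\varepsilon\delta\Big)=-\frac{\gamma^2e_J^2}{\mu_*}\varepsilon^2,\qquad\text{attained at }\delta_\varepsilon=-\frac{\gamma e_J\varepsilon}{3\kappa}.\tag{5.5}$$

### Upper bound

Fix a ground state, with variance $s^2=\langle(\phi-2e_J)^2\rangle$. Constants may now depend on this state.

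Tile space by cubes of side $R$. Let $\xi_x$ be $\phi_x$ minus the mean of $\phi$ over the points in the tile of $x$. By the ergodic theorem,
$$s_R^2:=R^{-3}\,\mathbb E\sum_{x\in\text{tile}}\xi_x^2\to s^2\qquad(R\to\infty).$$
Applying (B) tile by tile gives a field $Z$ with $|Z|\le C_R$ and $\operatorname{div}Z=4\pi\sum\xi_x\chi_x$.

Fix $R$, and for small $\varepsilon$ put
$$t=\frac{\gamma\varepsilon}{2\kappa},\qquad q_x=1-t\xi_x,\qquad \tilde E=E-tZ .$$
For a large cube $Q_S$ let $\tau_S=S^{-3}\sum_{x\in Q_S}\xi_x^2$. Integration by parts and (4.1) give
$$\frac1{8\pi}\operatorname*{avg}_{Q_S}|\tilde E|^2\le\frac1{8\pi}\operatorname*{avg}_{Q_S}|E|^2-t\tau_S+C_Rt^2+O(1/S).\tag{5.6}$$

We periodize by a simple form of the screening construction of [ACO, SS]. Divide $Q_S$ into cells of side $T$, with $S\in T\mathbb N$. Call a cell a boundary cell if it touches $\partial Q_S$, and an interior cell otherwise. Keep the charges $x$ for which $B_a(x)$ meets an interior cell.

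Let $\zeta$ be a cutoff that vanishes near $\partial Q_S$ and equals $1$ on $Q_{S-2}$. The function
$$\nu=1+\frac1{4\pi}\operatorname{div}(\zeta\tilde E)-\sum_{\text{kept}}q_x\chi_x$$
is bounded and vanishes on interior cells. Its integral over each boundary cell is $T^3+O(T^2)$. Fix $T$, independently of $S$ and of small $\varepsilon$, so that these integrals lie in $[T^3/2,2T^3]$. At the center of each boundary cell, place a charge equal to that integral.

The result is an $8a$-separated configuration on $\mathbb T_S$, with bounded charges of sum $S^3$. By (B), an admissible field for it is $\zeta\tilde E$ plus a bounded field supported in the boundary cells. There are $S^3+O(S^2)$ kept points, and $\sum_{\text{kept}}\xi_x=O(S^2)$. So (T), (3.1) and (5.6) give
$$W\le\frac1{8\pi}\operatorname*{avg}_{Q_S}|E|^2-d-k-t\tau_S+C_Rt^2+O(1/S).$$
With $m=m_*(1+\delta_\varepsilon)$, (5.4) gives
$$\mathcal I(m,q)=\kappa(\delta_\varepsilon^2+t^2\tau_S)+O(\varepsilon^3)+O(1/S).$$

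Insert these in (5.3), take expectations and let $S\to\infty$. Using (4.1) and (5.5),
$$\Phi(\varepsilon)\le\gamma e_J-\frac{\gamma^2s_R^2}{4\kappa}\,\varepsilon+C_R\varepsilon^2 .$$
Let $\varepsilon\to0$, then $R\to\infty$, and take the supremum over ground states:
$$\limsup_{\varepsilon\to0}\frac{\Phi(\varepsilon)-\gamma e_J}\varepsilon\le-\frac{\gamma^2\sigma^2}{4\kappa}.$$
By (5.2), this also proves $\sigma^2<\infty$.

### Lower bound

For each small $\varepsilon$, choose a minimizer $\Omega$ of density $\varepsilon^3$ on a torus so large that
$$\Big|\frac{\mathcal E_L(\Omega)}M-\mu_*-\Psi(\varepsilon)\Big|\le\varepsilon^3,\qquad\frac1M\le\varepsilon,\qquad|j_N-e_J|\le\varepsilon .$$
Let $(X,q)$ be given by (3.3), and put $\tau=\frac1N\sum(q_x-1)^2$. By Theorem 1 and (3.4),
$$\bar m=m_*(1+\delta),\qquad\delta=O(\varepsilon),\qquad W:=W(X,q)=e_J+O(\varepsilon).$$
Since $m_*b''(m_*)=2\kappa$, (2.14) and Proposition 7 give
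$$\tau\le\Big(\frac{\gamma^2\sigma^2}{4\kappa^2}+o(1)\Big)\varepsilon^2.\tag{5.7}$$

By Lemma 4, (2.12), (5.4) and $\sum(q_x-1)=0$,
$$\Psi(\varepsilon)\ge\kappa(\delta^2+\tau)+\gamma\varepsilon W+\tfrac23\gamma e_J\varepsilon\delta-C\varepsilon^3 .$$
By (5.5), this gives
$$\Phi(\varepsilon)\ge\frac{\kappa\tau}\varepsilon+\gamma W-C\varepsilon^2 .$$

Now fix $\theta\in[1/2,1)$. Use the same configuration in (5.3) at the lower density $(\theta\varepsilon)^3$, with $m=m_*(1+\delta_{\theta\varepsilon})$. The same expansion gives
$$\Phi(\theta\varepsilon)\le\frac{\kappa\tau}{\theta\varepsilon}+\gamma W+C\varepsilon^2 .$$
Subtracting eliminates $W$. By (5.7),
$$\Phi(\varepsilon)-\Phi(\theta\varepsilon)\ge-\frac{1-\theta}\theta\Big(\frac{\gamma^2\sigma^2}{4\kappa}+o(1)\Big)\varepsilon-C\varepsilon^2 .$$

Sum this over $\varepsilon,\theta\varepsilon,\theta^2\varepsilon,\dots$ and use (5.2):
$$\liminf_{\varepsilon\to0}\frac{\Phi(\varepsilon)-\gamma e_J}\varepsilon\ge-\frac1\theta\,\frac{\gamma^2\sigma^2}{4\kappa}.$$
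Letting $\theta\to1$ proves (5.1), and hence Theorem 3. ∎
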